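\documentclass[11pt,letterpaper]{amsart}

\usepackage{amssymb,enumitem,parskip}
\usepackage[margin=1in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}

\setlist[enumerate]{leftmargin=*}
\numberwithin{equation}{section}

\newtheorem{Prop}{Proposition}[section]
\newtheorem{Thm}[Prop]{Theorem}
\newtheorem{Lem}[Prop]{Lemma}
\newtheorem{corollary}[Prop]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Prop]{Definition}
\newtheorem{example}[Prop]{Example}
\newtheorem*{remark}{Remark}

\newcommand{\GG}{\mathbb{G}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\bb}{\mathbb{B}}
\newcommand{\bc}{\mathbb{C}}
\newcommand{\br}{\mathbb{R}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\ww}{\mathrm{W}}
\newcommand{\vv}{\mathrm{V}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\wh}{\widehat}
\newcommand{\cs}{\ensuremath{C^*}}
\newcommand{\SL}{\mathrm{SL}}
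\newcommand{\LUC}{\mathrm{LUC}}

\title[The Nondegeneracy Problem for Coactions]{The Nondegeneracy Problem for Coactions\\ of Locally Compact Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The covariant Stone--von Neumann Theorem and the crossed-product duality behind it both require a density condition, known as nondegeneracy or the Podle\'s condition. Whether every coaction of a locally compact group satisfies this condition is a question going back to Landstad's work of 1979, and the answer has been expected to be yes. We show that it is no. Our main theorem states that every reduced coaction of $G$ is nondegenerate if and only if the amenable radical of $G$ is open. Every other group has a degenerate reduced coaction on an extension of $\bc^2$ by the compact operators, for which Katayama duality fails. We also give a necessary and sufficient condition for all full coactions of $G$ to be nondegenerate. For second countable connected groups this condition is amenability. It holds for free groups, and it fails for infinite simple Kazhdan groups, which coact degenerately on $\bc^2$. Finally, we show that on elementary \cs-algebras the Podle\'s condition is automatic for every regular locally compact quantum group.
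\end{abstract}

\maketitle

\section{Introduction}

In the language of crossed products, the Stone--von Neumann Theorem says that the translation and multiplication operators of a locally compact group together produce the compact operators. Adding a coefficient algebra $A$ turns this into a duality theorem: taking the crossed product twice returns $A$, tensored with the compacts. To formulate the duality beyond abelian groups one needs coactions. Landstad \cite{Lan} developed these for \cs-algebras, Katayama \cite{Kat} proved the duality theorem for them, and Baaj and Skandalis \cite{BS93} extended it to regular multiplicative unitaries. The covariant Stone--von Neumann theorems of Huang and Ismert \cite{HI}, of Hall, Huang, and Quigg \cite{HHQ}, and of Hall, Huang, Krajczok, and Tobolski \cite{HHKT} are its representation-theoretic form. They depend on the fact that the operators of the Schr\"odinger representation span all of $\cK(L^2(\GG))\otimes A$.

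That fact requires a hypothesis which has no visible counterpart for group actions. A coaction $\alpha$ must be \emph{nondegenerate}, meaning that $(C_r^*(G)\otimes1)\alpha(A)$ spans a dense subspace of $C_r^*(G)\otimes A$, rather than merely lying in it. It has been an open problem since \cite{Lan} whether this hypothesis can fail. It holds for all coactions of amenable groups \cite{Lan,Kat} and for all reduced coactions of discrete groups \cite{BS89}. For full coactions the problem has been open even for discrete groups. It was asserted in \cite{Qui} that a full coaction is nondegenerate whenever its normalization is, but Kaliszewski and Quigg \cite{KQ} later withdrew the assertion, while recording the general belief that all coactions are nondegenerate. Meanwhile it has become customary to impose the condition by definition, both for groups \cite{EKQR} and for quantum groups \cite{Vae05,HHKT}. The discontinuous actions in \cite{BSV} do not bear on the problem, since they come from nonregular quantum groups and duals of groups are regular. To our knowledge, no degenerate coaction of a group has been exhibited before.

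In this article we solve the problem. Conventions are fixed in \S\ref{prelim}. In \S\ref{sec:pre} we work with an arbitrary regular quantum group, and give one criterion which forces the Podle\'s condition and another which produces a counterexample. We also show there that the condition is automatic on elementary \cs-algebras, so that for injective actions it can be dropped from the covariant Stone--von Neumann Theorem of \cite{HHKT}. In \S\ref{sec:main} we prove that every group dual satisfies one of the two criteria. This gives our main result, Theorem~\ref{main}: \emph{every reduced coaction of a locally compact group $G$ is nondegenerate if and only if the amenable radical of $G$ is open}. No countability assumption is needed. In particular, $\SL_2(\br)$ has a degenerate reduced coaction. In \S\ref{sec:full} we characterize the groups all of whose full coactions are nondegenerate. We show there that the assertion withdrawn in \cite{KQ} is false, even for discrete groups, and that normal coactions can be degenerate too.

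The link between the two halves of the main proof is an averaging theorem for $C_r^*(G)$. Its proof adapts the boundary argument of Breuillard, Kalantar, Kennedy, and Ozawa \cite{BKKO}, which Kennedy and Raum \cite{KR} used to show that $C_r^*(G)$ has a tracial state exactly when the amenable radical is open; see also \cite{FSW}. Passing between averages and invariant sets of states is an idea of Haagerup \cite{Haa} and Kennedy \cite{Ken}. The analogous nondegeneracy question for dual operator spaces is governed by the approximation property \cite{And}, and actions of quantum groups on such spaces are studied in \cite{CDK}. The answer for \cs-algebras is quite different, since nondegeneracy of reduced coactions is automatic for every discrete group and fails for $\SL_2(\br)$, which has the approximation property.

\section{Preliminaries}\label{prelim}

Tensor products of \cs-algebras are minimal, ideals are closed and two-sided, and $[X]$ is the closed linear span of $X$. We use leg numbering. Nondegenerate homomorphisms and slice maps are extended to multiplier algebras without comment. By Cohen's factorization theorem, every $\omega\in B^*$ has the form $\omega'(z\,\cdot\,)$ with $z\in B$. Hence, if $m\in M(B\otimes A)$ and $(B\otimes1)m\subseteq B\otimes A$, then every slice $(\omega\otimes\id)(m)$ lies in $A$.

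\subsection{Locally Compact Quantum Groups}

Let $\GG$ be a locally compact quantum group \cite{KV}. We follow the conventions of \cite{HHKT} and abbreviate
\[
C=C_0(\GG)\subseteq\bb(L^2(\GG)),\qquad \cK=\cK(L^2(\GG)).
\]
The left and right regular representations $\ww\in M(C\otimes\cK)$ and $\vv\in M(\cK\otimes C)$ satisfy
\begin{equation}\label{impl}
\Delta(x)=\ww^*(1\otimes x)\ww=\vv(x\otimes1)\vv^*\quad(x\in C),\qquad
(\Delta\otimes\id)(\ww)=\ww_{13}\ww_{23}.
\end{equation}
If $\GG$ is regular, then $[C_0(\GG^c)\,C_0(\wh\GG)]=\cK$, where $\GG^c$ is the commutant of $\GG$, and
\begin{equation}\label{reg}
[(C\otimes1)\ww^*(1\otimes\cK)]=C\otimes\cK,\qquad
[(1\otimes C)\vv^*(\cK\otimes1)]=\cK\otimes C;
\end{equation}
see \cite{BS93,BSV}. These are the only consequences of regularity that we need.

\subsection{Duals of Groups}\label{duals}

Let $G$ be a locally compact group, with left Haar measure $ds$ and left regular representation $\lambda$. For $\GG=\wh G$ we have $C=C_r^*(G)$ and $\Delta(\lambda_s)=\lambda_s\otimes\lambda_s$. The unitaries $\ww\in M(C\otimes C_0(G))$ and $\vv\in M(C_0(G)\otimes C)$ are the functions
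\[
\ww(s)=\lambda_s^*,\qquad \vv(s)=\lambda_s.
\]
The quantum group $\wh G$ is regular. Here \eqref{reg} can be seen directly: the functions $s\mapsto f(s)z\lambda_s^{\pm1}$, with $f\in C_0(G)$ and $z\in C$, span a dense subspace of $C_0(G,C)$ for either choice of sign, and $\cK=[C_0(G)\cK]$.

The \emph{amenable radical} of $G$ is its largest closed amenable normal subgroup. It is open exactly when $G$ has an open amenable normal subgroup.

\subsection{Boundaries}

A compact $G$-space $X$ is a \emph{boundary} if, for every probability measure $\nu$ on $X$, the weak$^*$ closure of $G\nu$ contains all point masses. Suppose that $G$ acts continuously and affinely on a compact convex set having no proper nonempty closed convex invariant subset. Then the closure of the set of extreme points is a boundary \cite[Theorem~III.2.3]{Gla}. We record a standard consequence.

\begin{Lem}\label{bdry}
Every locally compact group $G$ has a boundary $X$ such that each open subgroup of $G$ which fixes a point of $X$ is amenable.
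\end{Lem}

\begin{proof}
Let $\LUC(G)$ be the \cs-algebra of bounded continuous functions on which left translation is norm continuous. The group $G$ acts continuously on its state space. By Zorn's lemma and the theorem just quoted, this state space contains a boundary $X$. Let $N$ be an open subgroup fixing a point of $X$. Choose representatives $t$ for the cosets $Nt$, and extend $f\in\LUC(N)$ to $G$ by $\tilde f(nt)=f(n)$. Since $N$ is open, $f\mapsto\tilde f$ is a unital $N$-equivariant homomorphism into $\LUC(G)$. Composing it with the fixed point gives an invariant mean on $\LUC(N)$.
\end{proof}

\section{Actions Without the Podle\'s Condition}\label{sec:pre}

Throughout this section $\GG$ is a regular locally compact quantum group.

\begin{Def}\label{preaction}
A \emph{preaction} of $\GG$ on a \cs-algebra $A$ is an injective nondegenerate $*$-homomorphism $\alpha\colon A\to M(C\otimes A)$ such that
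\[
(\Delta\otimes\id)\circ\alpha=(\id\otimes\alpha)\circ\alpha
\qquad\text{and}\qquad
(C\otimes1)\alpha(A)\subseteq C\otimes A.
\]
It satisfies the \emph{Podle\'s condition} if $[(C\otimes1)\alpha(A)]=C\otimes A$. We write
\[
A_0=[(\omega\otimes\id)\alpha(a)\mid a\in A,\ \omega\in\bb(L^2(\GG))_*]\subseteq A.
\]
\end{Def}

Up to the order of the tensor factors, the preactions of $\wh G$ are the \emph{reduced coactions} of $G$ in the sense of \cite{Lan,Kat,LPRS}. A coaction is called \emph{nondegenerate} if it satisfies the Podle\'s condition, and \emph{degenerate} otherwise. Note that a degenerate coaction is still nondegenerate as a homomorphism; those we construct are unital.

The next proposition is essentially contained in \cite{Kat} and \cite[\S5]{BSV}.

\begin{Prop}\label{core}
Let $\alpha$ be a preaction of $\GG$ on $A$.
\begin{enumerate}
\item The space $A_0$ contains $(\omega\otimes\id)\alpha(a)$ for all $\omega\in C^*$ and $a\in A$.
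\item We have $[(C\otimes1)\alpha(A_0)]=C\otimes A_0$ and $[(\cK\otimes1)\alpha(A)]=\cK\otimes A_0$, and $A_0$ is a \cs-subalgebra of $A$.
\item The Podle\'s condition holds if and only if $A_0=A$.
\end{enumerate}
\end{Prop}

\begin{proof}
(1) Suppose that $f\in A^*$ vanishes on $A_0$. The operator $(\id\otimes f)\alpha(a)\in M(C)\subseteq\bb(L^2(\GG))$ is annihilated by all normal functionals, so it is zero. Thus $f$ vanishes on every slice of $\alpha(a)$, and the Hahn--Banach theorem applies.

(2) Let $\omega$ range over $\bb(L^2(\GG))_*$, which is an essential $\cK$-bimodule. We use in turn coassociativity with \eqref{impl}, the equality $(\cK\otimes C)\vv=\cK\otimes C$, and \eqref{reg}:
\begin{align*}
[(C\otimes1)\alpha(A_0)]
&=\bigl[(\omega\otimes\id\otimes\id)\bigl((\cK\otimes C)_{12}\vv_{12}\,\alpha(A)_{13}\,\vv_{12}^*\,\cK_1\bigr)\bigr]\\
&=\bigl[(\omega\otimes\id\otimes\id)\bigl(\alpha(A)_{13}\,C_2\vv_{12}^*\,\cK_1\bigr)\bigr]\\
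&=\bigl[(\omega\otimes\id\otimes\id)\bigl(\alpha(A)_{13}\,(\cK\otimes C)_{12}\bigr)\bigr]
=C\otimes A_0.
\end{align*}
Multiplying by $\cK\otimes1$ gives $\cK\otimes A_0\subseteq[(\cK\otimes1)\alpha(A)]$. Conversely, for $k\in\cK=[\cK C]$ the element $(k\otimes1)\alpha(a)$ lies in $\cK\otimes A$ and has all its matrix entries in $A_0$. It therefore lies in $\cK\otimes A_0$. Finally, $A_0$ is self-adjoint, so
\[
(\cK\otimes A_0)(\cK\otimes A_0)\subseteq[(\cK\otimes1)\alpha(A)\alpha(A)(\cK\otimes1)]\subseteq\cK\otimes A_0,
\]
and $A_0$ is an algebra.

(3) One implication follows from (2), and the other by slicing the Podle\'s condition.
\end{proof}

The Schr\"odinger representation of \cite{HHKT} makes sense for any preaction. Its operators span the usual spatial model of the reduced double crossed product, which by Proposition~\ref{core} is
\begin{equation}\label{double}
D(\alpha):=[(C_0(\GG^c)\,C_0(\wh\GG)\otimes1)\alpha(A)]=\cK\otimes A_0.
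\end{equation}
So duality always recovers $A_0$, and the question is whether $A_0$ can be smaller than $A$. For the coefficient algebras of the covariant Stone--von Neumann Theorem it cannot.

\begin{Prop}\label{elem}
Every preaction of $\GG$ on an elementary \cs-algebra satisfies the Podle\'s condition.
\end{Prop}

\begin{proof}
Let $A=\cK(\cH)$. The representation $\alpha$ of $A$ on $L^2(\GG)\otimes\cH$ extends normally to an action of $\GG$ on the von Neumann algebra $\bb(\cH)$. For any action $\alpha$ on a von Neumann algebra $N$, the algebras $\bb(L^2(\GG))\otimes1$ and $\alpha(N)$ generate $\bb(L^2(\GG))\mathbin{\bar\otimes}N$ \cite[Theorem~2.6]{Vae01}. It follows that $\cK\otimes A_0=[(\cK\otimes1)\alpha(A)]$ acts irreducibly. Hence $A_0$ is an irreducible \cs-subalgebra of $\cK(\cH)$, and so equals $\cK(\cH)$.
\end{proof}

Our first criterion combines the known arguments for amenable groups and for discrete groups.

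\begin{Prop}\label{suff}
Suppose that there are a compact quantum group $\HH$ of Kac type and a surjective $*$-homomorphism $q$ from $C$ onto the reduced algebra $C(\HH)$, with $(q\otimes q)\circ\Delta=\Delta_\HH\circ q$. Then every preaction of $\GG$ satisfies the Podle\'s condition.
\end{Prop}

\begin{proof}
Let $\alpha$ be a preaction on $A$, and put $\beta=(q\otimes\id)\circ\alpha$. Choosing $z\in C$ with $q(z)=1$, we see that
\[
\beta(a)=(q\otimes\id)\bigl((z\otimes1)\alpha(a)\bigr)\in C(\HH)\otimes A.
\]
Clearly $(\Delta_\HH\otimes\id)\circ\beta=(\id\otimes\beta)\circ\beta$. With $Z=(q\otimes\id)(\ww)$, coassociativity and \eqref{impl} give $(\id\otimes\alpha)\beta(a)=Z_{12}^*\alpha(a)_{23}Z_{12}$. Thus $\beta$ is injective.

Let $h$ be the Haar state of $\HH$, which is a trace, $\Lambda$ its GNS map, and $S$ the antipode. The formula $R\Lambda(x)=(\Lambda\otimes\Lambda)\Delta_\HH(x)$ defines an isometry $R$. The unital completely positive map $E=R^*(\,\cdot\,)R$ on $C(\HH)\otimes C(\HH)$ satisfies $E\circ\Delta_\HH=\id$. For $x,y,c$ in the Hopf $*$-algebra $\mathrm{Pol}(\HH)$, the orthogonality relations for matrix coefficients give
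\[
(h\otimes h)\bigl((x\otimes y)\Delta_\HH(c)\bigr)=(h\otimes h)\bigl((S(x)\otimes c)\Delta_\HH(y)\bigr).
\]
Since $h$ is a trace, the left side with $c=c_2c_1^*$ equals $\langle\Lambda(c_1),E(x\otimes y)\Lambda(c_2)\rangle$. We conclude that
\[
E(x\otimes y)=(\omega_x\otimes\id)\Delta_\HH(y),\qquad\text{where }\omega_x=h(S(x)\,\cdot\,),
\]
and by continuity this holds for all $y\in C(\HH)$.

Now consider the contraction $F=(E\otimes\id)\circ(\id\otimes\beta)$ on $C(\HH)\otimes A$. For $x\in\mathrm{Pol}(\HH)$ and $b\in A$ we have
\[
F(x\otimes b)=(\omega_x\otimes\id\otimes\id)(\Delta_\HH\otimes\id)\beta(b)
=\beta\bigl(((\omega_x\circ q)\otimes\id)\alpha(b)\bigr),
\]
which lies in $\beta(A_0)$ by Proposition~\ref{core}(1). So the range of $F$ is contained in the closed space $\beta(A_0)$. But $F(\beta(a))=(E\Delta_\HH\otimes\id)\beta(a)=\beta(a)$ for every $a\in A$. As $\beta$ is injective, $A=A_0$.
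\end{proof}

\begin{example}
Proposition~\ref{suff} applies to every coamenable regular quantum group, with $\HH$ trivial and $q$ the counit. It also applies to every compact quantum group of Kac type, with $q=\id$.
\end{example}

\begin{example}\label{openrad}
Let $N$ be an open amenable normal subgroup of $G$. The trivial representation of $N$ is weakly contained in its regular representation. Inducing to $G$, we find that the representation of $G$ on $\ell^2(G/N)$ is weakly contained in $\lambda$. This gives a surjection $q\colon C_r^*(G)\to C_r^*(G/N)$ with $q(\lambda_s)=\lambda_{sN}$. Thus Proposition~\ref{suff} applies to $\wh G$, with $\HH$ the dual of the discrete group $G/N$.
\end{example}

We turn to the obstruction. A preaction is isometric, but nothing in Definition~\ref{preaction} prevents $(z\otimes1)\alpha(a)$ from being much smaller than $a$. For a unit vector $\xi\in L^2(\GG)$, write $\theta_\xi$ for the projection onto $\bc\xi$.

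\begin{Def}
We say that $\GG$ has \emph{vanishing averages} if there is a sequence of unit vectors $\xi_n\in L^2(\GG)$ such that
\[
\|(z\otimes1)\ww^*(1\otimes\theta_{\xi_n})\|\longrightarrow0\qquad\text{for every }z\in C.
\]
\end{Def}

The name comes from the case $\GG=\wh G$, in which the description of $\ww$ in \S\ref{duals} gives
\begin{equation}\label{avg}
\|(z\otimes1)\ww^*(1\otimes\theta_\xi)\|^2=\|T_\xi(z^*z)\|,
\qquad
T_\xi(y):=\int_G|\xi(s)|^2\,\lambda_s^*y\lambda_s\,ds.
\end{equation}

\begin{Prop}\label{construct}
Suppose that $\GG$ has vanishing averages, witnessed by $(\xi_n)$. On the Hilbert space $\cH=L^2(\GG)\otimes\ell^2(\mathbb N)$, put
\[
P=\sum_n\theta_{\xi_n}\otimes e_{nn},\qquad
A=\cK(\cH)+\bc P+\bc1,\qquad
\alpha(a)=\ww_{12}^*(1\otimes a)\ww_{12}.
\]
Then $\alpha$ is a unital preaction of $\GG$ on $A$, and $A_0=\cK(\cH)+\bc1\neq A$. Moreover, $D(\alpha)$ is not isomorphic to $\cK\otimes A$.
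\end{Prop}

\begin{proof}
The trivial quantum group does not have vanishing averages, so $\dim L^2(\GG)\geq2$. The projection $P$ therefore has infinite rank and infinite corank, and $A/\cK(\cH)\cong\bc^2$.

By \eqref{reg}, and since $\ww\in M(C\otimes\cK)$, we have $[(C\otimes1)\alpha(\cK(\cH))]=C\otimes\cK(\cH)$. For $z\in C$, the operator
\[
(z\otimes1)\alpha(P)=\sum_n\bigl((z\otimes1)\ww^*(1\otimes\theta_{\xi_n})\ww\bigr)\otimes e_{nn}
\]
is block diagonal. Its blocks lie in $C\otimes\cK$, and their norms tend to zero by hypothesis. Hence it belongs to $C\otimes\cK(\cH)$. Since $\alpha(1)=1$, we obtain
\begin{equation}\label{small}
[(C\otimes1)\alpha(A)]=C\otimes(\cK(\cH)+\bc1)\subseteq C\otimes A.
\end{equation}
This inclusion and its adjoint show that $\alpha(A)$ multiplies $C\otimes A$, which acts nondegenerately on $L^2(\GG)\otimes\cH$. So $\alpha$ is an injective unital $*$-homomorphism into $M(C\otimes A)$. It is coassociative because $(\Delta\otimes\id)(\ww)=\ww_{13}\ww_{23}$. Slicing \eqref{small} identifies $A_0$.

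Finally, by \eqref{double}, the spectrum of $D(\alpha)$ has two points, while that of $\cK\otimes A$ has three.
\end{proof}

\section{The Nondegeneracy Theorem}\label{sec:main}

We now take $\GG=\wh G$, so that $C=C_r^*(G)$. It remains to show that every group not covered by Example~\ref{openrad} is covered by Proposition~\ref{construct}. The essential step is the following averaging theorem.

\begin{Thm}\label{averaging}
Let $G$ be a locally compact group whose amenable radical is not open, and let $z\in C_r^*(G)$ be positive. Then $0$ lies in the norm-closed convex hull of $\{\lambda_s^*z\lambda_s\mid s\in G\}$.
\end{Thm}

\begin{proof}
Suppose that this convex hull has distance $c>0$ from $0$. We shall find an open amenable normal subgroup of $G$.

\emph{Step 1: a compact invariant set of states.} The Hahn--Banach theorem gives a self-adjoint functional of norm at most one which is at least $c$ on the convex hull. As the hull consists of positive elements, the positive part of this functional has the same properties. Thus
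\[
\cS=\{\phi\in C^*\mid\phi\geq0,\ \|\phi\|\leq1,\ \phi(\lambda_s^*z\lambda_s)\geq c\text{ for all }s\in G\}
\]
is nonempty. It is convex, weak$^*$ compact, and invariant under the maps $\phi\mapsto\phi(\lambda_s^*\cdot\lambda_s)$. By Zorn's lemma it contains a minimal nonempty closed convex invariant subset $\cS_0$.

For $\phi_0\in\cS_0$, the set $\{\phi\in\cS_0\mid\|\phi\|\leq\|\phi_0\|\}$ is again nonempty, closed, convex, and invariant, so it is all of $\cS_0$. The norm is therefore constant on $\cS_0$, and it is nonzero because $c>0$. After rescaling, we may assume that $\cS_0$ is a weak$^*$ compact invariant set of \emph{states} of $C$.

\emph{Step 2: a uniform neighborhood of the identity.} An increasing approximate unit of $C$ converges to $1$ pointwise on $\cS_0$, hence uniformly by Dini's theorem. Choose $b\in C$ with $0\leq b\leq1$ and $\phi(b)\geq\frac{15}{16}$ for all $\phi\in\cS_0$. Then choose a neighborhood $O$ of the identity such that $\|\lambda_gb-b\|\leq\frac14$ for $g\in O$.

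Let $\psi$ be any state of $\bb(L^2(G))$ whose restriction to $C$ lies in $\cS_0$. The Cauchy--Schwarz inequality gives $|\psi(\lambda_g(1-b))|\leq\psi(1-b)^{1/2}\leq\frac14$. Consequently
\begin{equation}\label{near}
|\psi(\lambda_g)-1|\leq|\psi(\lambda_g(1-b))|+\|\lambda_gb-b\|+\psi(1-b)<1\qquad(g\in O).
\end{equation}

\emph{Step 3: the set $O$ acts trivially on a boundary.} Let $X$ be as in Lemma~\ref{bdry}. Fix $x_0\in X$, and represent $C(X)$ on $L^2(G)$ by $(m(f)\eta)(t)=f(tx_0)\eta(t)$. Then $\lambda_s^*m(f)\lambda_s=m(f(s\,\cdot\,))$. Extend some element of $\cS_0$ to a state $\psi_0$ of $\bb(L^2(G))$, and let $\nu=\psi_0\circ m$, a probability measure on $X$.

Given $x\in X$, choose a net $(s_i)$ with $s_i\nu\to\delta_x$. Let $\psi$ be a weak$^*$ cluster point of the states $\psi_0(\lambda_{s_i}^*\cdot\lambda_{s_i})$. Then $\psi|_C\in\cS_0$, and $\psi(m(f))=f(x)$ for $f\in C(X)$. In particular, $m(C(X))$ lies in the multiplicative domain of $\psi$, so that
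\[
f(x)\psi(\lambda_g)=\psi(m(f)\lambda_g)=\psi\bigl(\lambda_g\,m(f(g\,\cdot\,))\bigr)=\psi(\lambda_g)f(gx).
\]
For $g\in O$ we have $\psi(\lambda_g)\neq0$ by \eqref{near}, and hence $gx=x$.

The set $O$ does not depend on $x$, so the kernel of the action of $G$ on $X$ is an open normal subgroup. It is amenable by Lemma~\ref{bdry}, contrary to hypothesis.
\end{proof}

Proposition~\ref{construct} needs one sequence of averages which works for all $z$. Positivity provides such a sequence even when $C_r^*(G)$ is not separable.

\begin{corollary}\label{vanish}
If the amenable radical of $G$ is not open, then $\wh G$ has vanishing averages.
\end{corollary}

\begin{proof}
Take a nonzero $k\in C_c(G)$ with $k\geq0$, and put $f_0=k^**k$. Then $f_0$ is a nonnegative continuous function with $f_0(e)>0$, and $z_0=\lambda(f_0)$ is a positive operator. By Theorem~\ref{averaging}, for each $n$ there is a convex combination $y_n=\sum_it_i\lambda_{s_i}^*z_0\lambda_{s_i}$ with $\|y_n\|<1/n$. Let $Q$ be a compact neighborhood of the identity, and define a unit vector $\xi_n\geq0$ by $\xi_n^2=|Q|^{-1}\sum_it_i1_{s_iQ}$. Then
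\[
\|T_{\xi_n}(z_0)\|=\Bigl\|\frac1{|Q|}\int_Q\lambda_s^*y_n\lambda_s\,ds\Bigr\|<\frac1n.
\]

By \eqref{avg}, the set $L=\{z\in C\mid\|T_{\xi_n}(z^*z)\|\to0\}$ is a closed left ideal of $C$, and we must show that $L=C$. If $f\in C_c(G)$ is nonnegative and supported close enough to $e$, then $f^**f\leq rf_0$ pointwise for some constant $r$. For every $\eta\in L^2(G)$ it follows that
\[
\bigl|T_{\xi_n}(\lambda(f^**f))\eta\bigr|\leq r\,T_{\xi_n}(z_0)|\eta|\qquad\text{almost everywhere}.
\]
Therefore $\lambda(f)\in L$. Such elements include an approximate unit of $C$, so $L=C$.
\end{proof}

We can now prove the main result.

\begin{Thm}\label{main}
For a locally compact group $G$, the following are equivalent:
\begin{enumerate}
\item every reduced coaction of $G$ is nondegenerate;
\item Katayama duality $D(\alpha)\cong\cK(L^2(G))\otimes A$ holds for every reduced coaction $(A,\alpha)$ of $G$;
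\item the amenable radical of $G$ is open;
\item $C_r^*(G)$ has a tracial state;
\item $\wh G$ does not have vanishing averages.
\end{enumerate}
If these conditions fail, then $G$ has a degenerate reduced coaction on a unital extension of $\bc^2$ by an elementary \cs-algebra. This algebra is separable if $G$ is second countable.
\end{Thm}

\begin{proof}
The implication (3)$\Rightarrow$(1) is Example~\ref{openrad}, and (1)$\Rightarrow$(2) follows from \eqref{double} and Proposition~\ref{core}(3). Proposition~\ref{construct} gives (2)$\Rightarrow$(5), as well as the final assertions. Corollary~\ref{vanish} gives (5)$\Rightarrow$(3).

The equivalence of (3) and (4) is the theorem of Kennedy and Raum \cite{KR}, and it also follows from the above. If (3) holds, compose the map $q$ of Example~\ref{openrad} with the canonical trace of $C_r^*(G/N)$ to obtain (4). If $\tau$ is a tracial state, then $\|T_\xi(z^*z)\|\geq\tau(T_\xi(z^*z))=\tau(z^*z)$ for all unit vectors $\xi$, which gives (5).
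\end{proof}

\begin{corollary}
Let $G$ be almost connected, or nondiscrete and topologically simple. Then every reduced coaction of $G$ is nondegenerate if and only if $G$ is amenable.
\end{corollary}

\begin{proof}
In both cases every open normal subgroup of $G$ has finite index.
\end{proof}

\section{Full Coactions}\label{sec:full}

Write $U=C^*(G)$, with canonical unitaries $u_s\in M(U)$, comultiplication $\Delta^u(u_s)=u_s\otimes u_s$, and trivial character $\varepsilon$. Let $I$ be the kernel of $\lambda\colon U\to C_r^*(G)$. A \emph{full coaction} \cite{Qui} is defined as in Definition~\ref{preaction}, with $(U,\Delta^u)$ in place of $(C,\Delta)$. It is \emph{nondegenerate} if $[(U\otimes1)\alpha(A)]=U\otimes A$, and \emph{normal} if $(\lambda\otimes\id)\circ\alpha$ is injective. Its \emph{normalization} is the coaction induced on the quotient of $A$ by the kernel of $(\lambda\otimes\id)\circ\alpha$. We now put
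\[
A_0=[((\omega\circ\lambda)\otimes\id)\alpha(a)\mid a\in A,\ \omega\in\bb(L^2(G))_*].
\]

Let $\vv^u\in M(C_0(G)\otimes U)$ be the function $s\mapsto u_s$. Fell's absorption principle reads
\begin{equation}\label{fell}
(\lambda\otimes\id)\Delta^u(y)=\vv^u(\lambda(y)\otimes1)\vv^{u*}\qquad(y\in U).
\end{equation}
As in \S\ref{duals}, we have $[(1\otimes U)\vv^{u*}(\cK\otimes1)]=\cK\otimes U$. So the computation in Proposition~\ref{core}(2), with $\vv^u$ in place of $\vv$, shows that $[(U\otimes1)\alpha(A_0)]=U\otimes A_0$. Hence a full coaction is again nondegenerate if and only if $A_0=A$.

Call an ideal $Y$ of $U$ \emph{invariant} if $(U\otimes1)\Delta^u(Y)\subseteq U\otimes Y$.

\begin{Thm}\label{full}
A locally compact group $G$ has a degenerate full coaction if and only if $I$ contains a nonzero invariant ideal $Y$. In that case $\Delta^u$ restricts to a degenerate full coaction on $Y+\bc1$, whose normalization is the trivial coaction on $\bc$.
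\end{Thm}

\begin{proof}
Let $Y\subseteq I$ be nonzero and invariant, and put $A=Y+\bc1\subseteq M(U)$. Then $(U\otimes1)\Delta^u(A)\subseteq U\otimes A$. Thus $\Delta^u$ restricts to a unital $*$-homomorphism $\alpha\colon A\to M(U\otimes A)$, which is injective and coassociative. By \eqref{fell}, the kernel of $(\lambda\otimes\id)\circ\alpha$ is $Y$. Hence $A_0=\bc1\neq A$, and the normalization is as stated.

Conversely, let $\alpha$ be a degenerate full coaction on $A$. Choose a nonzero $f\in A^*$ vanishing on $A_0$, and consider the completely bounded map
\[
\kappa=(\id\otimes f)\circ\alpha\colon A\longrightarrow M(U).
\]
By the choice of $f$, we have $\lambda\circ\kappa=0$. Coassociativity gives $\alpha((\varepsilon\otimes\id)\alpha(a))=\alpha(a)$, so $(\varepsilon\otimes\id)\circ\alpha=\id$ by injectivity. Therefore $\varepsilon\circ\kappa=f\neq0$. It follows that $Y=[U\kappa(A)U]$ is a nonzero ideal contained in $I$.

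For $z,z'\in U$, the map $z'\kappa(\,\cdot\,)$ takes values in $Y$, and coassociativity gives
\[
(z\otimes z')\Delta^u(\kappa(a))=\bigl(\id\otimes z'\kappa(\,\cdot\,)\bigr)\bigl((z\otimes1)\alpha(a)\bigr)\in U\otimes Y.
\]
Since $(U\otimes1)\Delta^u(U)\subseteq U\otimes U$ and $U\otimes Y$ is an ideal of $M(U\otimes U)$, the ideal $Y$ is invariant.
\end{proof}

\begin{corollary}
Suppose that $C^*(G)$ is exact, as is the case when $G$ is of type I, or is second countable and connected \cite{Con}. Then every full coaction of $G$ is nondegenerate if and only if $G$ is amenable.
\end{corollary}

\begin{proof}
For $z\in U$ and $y\in I$, the element $(z\otimes1)\Delta^u(y)$ of $U\otimes U$ is annihilated by $\id\otimes\lambda$, by \eqref{fell} and cocommutativity. By exactness it lies in $U\otimes I$. So $I$ itself is invariant, and $I=0$ exactly when $G$ is amenable.
\end{proof}

Among nonamenable discrete groups both possibilities occur. Recall that if $G$ has property (T), then $U$ contains the \emph{Kazhdan projection} $p$ \cite{AW}. This is a central projection which acts in every unitary representation as the projection onto the invariant vectors.

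\begin{corollary}\label{kazhdan}
Let $G$ be an infinite discrete group with property {\rm(T)} whose finite-dimensional unitary representations are all trivial. Then $G$ has a degenerate full coaction on $\bc^2$ whose normalization is nondegenerate.
\end{corollary}

\begin{proof}
Let $\pi$ be a faithful representation of $U$. An invariant vector of $\pi\otimes\pi$ is a Hilbert--Schmidt intertwiner from $\bar\pi$ to $\pi$. The closures of its range and of the range of its adjoint are sums of finite-dimensional subrepresentations, and so consist of invariant vectors. Hence $\Delta^u(p)=p\otimes p$ in the minimal tensor product, and the ideal $\bc p$ is invariant. It lies in $I$ because $G$ is infinite. Now apply Theorem~\ref{full}.
\end{proof}

Explicitly, if $d$ is a minimal projection of $\bc^2$, the coaction is given by $\alpha(1)=1$ and $\alpha(d)=p\otimes d$. The hypothesis holds for every infinite simple group with property (T), because finitely generated linear groups are residually finite. Such groups exist; see \cite{CR}. Corollary~\ref{kazhdan} thus disproves the implication left open in \cite{KQ}.

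\begin{corollary}
Let $G$ be a discrete group with nonzero finite-dimensional unitary representations $\pi_n$ such that $\limsup_n\|\pi_n(x)\|\leq\|\lambda(x)\|$ for all $x\in\bc[G]$. Then every full coaction of $G$ is nondegenerate. By \cite{HT}, this applies to free groups of finite rank.
\end{corollary}

\begin{proof}
The inequality extends to all $x\in U$, so $\|\pi_n(x)\|\to0$ for $x\in I$. Consequently $\|(\bar\pi_n\otimes\pi_n)(w)\|\to0$ for $w\in U\otimes I$. Let $Y\subseteq I$ be an invariant ideal and let $y\in Y$, so that $\Delta^u(y)\in U\otimes Y$. Since $\bar\pi_n\otimes\pi_n$ contains the trivial representation,
\[
|\varepsilon(y)|\leq\|(\bar\pi_n\otimes\pi_n)\Delta^u(y)\|\longrightarrow0.
\]
Thus $\varepsilon$ vanishes on $Y$, and then $y=(\id\otimes\varepsilon)\Delta^u(y)=0$ for every $y\in Y$. Theorem~\ref{full} completes the proof.
\end{proof}

The coactions constructed in Theorem~\ref{full} are not normal. By Theorem~\ref{main}, normal coactions are nondegenerate whenever the amenable radical is open. Our last result shows that normality alone is not enough.

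\begin{Prop}
The group $G=\SL_3(\br)$ has a degenerate normal full coaction.
\end{Prop}

\begin{proof}
Since $G$ has property (T), $U=\bc p\oplus J$ with $J=\ker\varepsilon$. We use the uniform decay of matrix coefficients \cite{Oh}. Let $K=\mathrm{SO}(3)$. There is a function $\Phi\in C_0(G)$ such that, in every unitary representation $\pi$ without nonzero invariant vectors, any $K$-finite unit vectors $v,w$ satisfy
\[
|\langle v,\pi(s)w\rangle|\leq(\dim[\pi(K)v]\cdot\dim[\pi(K)w])^{1/2}\,\Phi(s).
\]
The elements $z\in J$ which are supported on the right by finitely many $K$-types are dense in $J$. It follows that $\|zu_sz^*\|\to0$ as $s\to\infty$, for every $z\in J$.

Fix a strictly positive $z\in J$ of norm one. For each $n$, choose $s_1,\dots,s_n\in G$ such that $\|zu_{s_i}u_{s_j}^*z\|\leq1/n$ whenever $i\neq j$. The \cs-identity gives
\[
\Bigl\|\frac1n\sum_iu_{s_i}^*z^2u_{s_i}\Bigr\|
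=\frac1n\bigl\|(zu_{s_i}u_{s_j}^*z)_{i,j}\bigr\|_{M_n(U)}\leq\frac2n.
\]
Define $\xi_n$ from these points as in the proof of Corollary~\ref{vanish}, and let $\ww^u\in M(U\otimes C_0(G))$ be the function $s\mapsto u_s^*$. The set of $y\in J$ with $\|(y\otimes1)\ww^{u*}(1\otimes\theta_{\xi_n})\|\to0$ is a closed left ideal of $J$ containing $z$, so it equals $J$.

Let $P$ and $A$ be as in Proposition~\ref{construct}, and put $\alpha^u(a)=\ww^{u*}_{12}(1\otimes a)\ww^u_{12}$. The argument given there shows that
\[
(U\otimes1)\alpha^u(\cK(\cH))\subseteq U\otimes\cK(\cH)
\qquad\text{and}\qquad
(J\otimes1)\alpha^u(P)\subseteq U\otimes\cK(\cH).
\]
Moreover, $(p\otimes1)\alpha^u(P)=p\otimes P\in U\otimes A$. Thus $\alpha^u$ is a full coaction on $A$. Since $\lambda(J)=C_r^*(G)$, the vectors $\xi_n$ witness vanishing averages, and $(\lambda\otimes\id)\circ\alpha^u$ is the reduced coaction of Proposition~\ref{construct}. That map is injective and has $A_0\neq A$, so $\alpha^u$ is normal and degenerate.
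\end{proof}

\begin{remark}
For general regular quantum groups, Propositions~\ref{suff} and~\ref{construct} do not exhaust all cases. A compact quantum group never has vanishing averages, and we do not know whether every preaction of a compact quantum group which is not of Kac type satisfies the Podle\'s condition. We also do not know a purely group-theoretic form of the criterion in Theorem~\ref{full}.
\end{remark}

\end{document}
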